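\documentclass[10pt, reqno, a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{lmodern}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Cart}{\mathcal{C}art}
\newcommand{\Cone}{\mathcal{C}one}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Le}{Lemma}[section]
\newtheorem{Ko}[Le]{Corollary}
\newtheorem{Theo}[Le]{Theorem}
\newtheorem*{TheoB}{Theorem}
\newtheorem{Prop}[Le]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Le]{Definition}
\newtheorem{Bem}[Le]{Remark}
\newtheorem{Bsp}[Le]{Example}
\newtheorem*{BspB}{Example}

\title{Compact Moduli of Cartier Modules}
\author{Claude}
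\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $F$-pure Cartier modules with a given Hilbert polynomial on a projective scheme form a proper algebraic stack with finite diagonal and projective coarse moduli space. No stability condition is needed. This yields quasi-projective moduli spaces of perverse $\Fp$-sheaves together with canonical compactifications. It also implies that, over a base of any dimension, test modules become flat and compatible with base change after an alteration. By the same method we construct a proper moduli stack with projective coarse space which compactifies the moduli of a given bounded class of canonically polarized manifolds, in every dimension and every positive characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

A Cartier module is a coherent sheaf $M$ together with a linear map $\kappa\colon F_*M\to M$, where $F$ is the Frobenius. These objects tie together two parts of geometry in characteristic $p$. On the one hand they are the natural home of test ideals \cite{Bli13}, and Blickle and St\"abler \cite{BS16} showed that the test module $\tau$ is an additive functor on them. On the other hand, up to nilpotence they are dual to perverse constructible $\Fp$-sheaves \cite{EK04}, \cite{BB11}, \cite{Bau23}.

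On both sides the behavior in families is a source of trouble. Test modules commute with smooth pullback, but for a finite dominant map $f$ there is only an inclusion $\tau\circ f^!\subseteq f^!\circ\tau$ \cite[Section 6]{BS16}. The relative theory of Patakfalvi, Schwede and Zhang \cite{PSZ18} produces sequences of ideals which are only shown to stabilize over a dense open subset of the base. The nearby cycles of an $\Fp$-sheaf need not be constructible, and finding a substitute for them is one of the motivations of \cite{BS16}. Behind all of this lies the question of what the limit of a degenerating family of Cartier modules should be. In this article we answer it by constructing compact moduli spaces.

Recall that $M$ is \emph{$F$-pure} if $\kappa$ is surjective. Every Cartier module agrees with an $F$-pure one up to nilpotence, and test modules are $F$-pure. An $F$-pure module is \emph{minimal} if it has no non-zero nilpotent submodule. Perverse $\Fp$-sheaves correspond to minimal modules, so on a projective scheme they have a Hilbert polynomial. Families of Cartier modules are defined by means of the relative Frobenius, see Section \ref{SecFamilies}. Our main result is the following.

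\begin{TheoB}
Let $X\subseteq\PP^n_B$ be a closed subscheme, where $B$ is a noetherian $\Fp$-scheme, and let $\Cart_{X,P}$ be the stack of flat families of $F$-pure Cartier modules on $X$ with Hilbert polynomial $P$.
\begin{enumerate}
\item (Theorem \ref{MainModuli}) $\Cart_{X,P}$ is a proper algebraic stack over $B$ with finite diagonal. Its coarse moduli space is projective over $B$, and $\det H^0(M(m))$ is ample for all $m\gg0$.
\item (Theorem \ref{PerverseModuli}) If $B$ is the spectrum of an algebraically closed field, then the perverse $\Fp$-sheaves on $X$ with Hilbert polynomial $P$ are parametrized by an open subscheme of this projective scheme.
\end{enumerate}
\end{TheoB}

There is no hypothesis on the singularities of $X$ or on the ramification, and the sheaves need not be semistable or of pure dimension. In contrast to moduli of semistable sheaves or of complex local systems, no two non-isomorphic objects are identified. The following example shows what happens at the boundary.

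\begin{BspB}
For $u\in k$ let $f_u\colon\PP^1\to\PP^1$ be given by $x=z^p-u^{p-1}z$, and let $M_u=f_{u*}\omega_{\PP^1}$ with the Cartier operator. This is a flat family of $F$-pure Cartier modules. For $u\neq0$ the map $f_u$ is the Artin--Schreier cover $y^p-y=x/u^p$, where $y=z/u$, and $M_u$ is minimal. As $u$ tends to $0$ the coefficient $1/u^p$ escapes to infinity. The limit is $M_0=F_*\omega_{\PP^1}$, which is still $F$-pure but has a nilpotent submodule of rank $p-1$.
\end{BspB}

So one has to allow nilpotent submodules while forbidding nilpotent quotients. The reason why this condition is exactly right is a statement in invariant theory. Consider linear maps $\psi\colon E^{\oplus s}\to F^*E$ for a vector space $E$, with the action of $\GL(E)$ linearized by the determinant. Since Frobenius multiplies weights by $p$, the Hilbert--Mumford criterion shows that
\[
\psi\text{ is semistable}\iff\psi\text{ is stable}\iff\psi\text{ is surjective}.
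\]
We prove this in Section \ref{SecGIT}. In Section \ref{SecModuli} we show that $M\mapsto E=H^0(M(m))$ defines a finite morphism from $\Cart_{X,P}$ to the resulting quotient stack. Perverse sheaves are treated in Section \ref{SecPerverse}.

In Section \ref{SecTest} we return to test modules. Properness of the moduli stack takes over the role that semistable reduction plays in characteristic zero.

\begin{TheoB}[Theorem \ref{TestFlattening}]
Let $S$ be a variety over a perfect field, $X\to S$ a separated morphism of finite type and $M$ a Cartier module on $X/S$. Then there is a smooth alteration $S'\to S$ and a flat family $N$ of $F$-pure Cartier modules over $S'$ with the following property. For every smooth alteration $S''\to S'$, every non-zero ideal $\mathfrak a\subseteq\OO_{S''}$ and every $t\geq0$ the strict transform $M''$ of $M$ satisfies
\[
\tau(M''\otimes\omega_{S''},\mathfrak a^t)=N_{S''}\otimes\tau(\omega_{S''},\mathfrak a^t).
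\]
\end{TheoB}

In particular, the test module becomes flat over the base and commutes with all further smooth alterations. This is a counterpart, for the substitute of nearby cycles proposed in \cite{BS16}, of Orgogozo's theorem \cite{Org06} that $\ell$-torsion nearby cycles over a general base commute with base change after a modification.

A second motivation for studying $F$-singularities in families is the wish for compact moduli spaces of varieties in characteristic $p$ (see the introduction of \cite{PSZ18}). The construction in characteristic zero \cite{Kol23} rests on semistable reduction and the minimal model program. In Section \ref{SecVarieties} we give a different compactification which uses neither. The Frobenius trace acts on the canonical ring of a variety, and we regard this ring as a graded $F$-pure Cartier module over the symmetric algebra of its own degree one part. We call such a module a \emph{Cartier cone}.

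\begin{TheoB}
Let $q$ be a power of $p$.
\begin{enumerate}
\item (Theorem \ref{ConeModuli}) The Cartier cones for the $q$-power Frobenius with a given Hilbert function $h$ form a proper algebraic stack $\Cone_{q,h}$ over $\Fp$ with finite diagonal and projective coarse moduli space.
\item (Theorem \ref{VarietiesOpen}) Let $\mathcal M$ be an open substack of finite type of the stack of canonically polarized manifolds, or more generally of $F$-pure Gorenstein canonically polarized schemes, with a given Hilbert polynomial. For $q\gg0$ the assignment $X\mapsto\bigoplus_{j\geq1}H^0(X,\omega_X^{(q-1)j})$ is an open immersion $\mathcal M\to\Cone_{q,h}$.
\end{enumerate}
\end{TheoB}

Thus, once $q$ is fixed, every degeneration has a unique limit after a finite base change, and this limit has finitely many automorphisms. The limit is in general a module and not a variety, and we make no claim on the existence of semi-log canonical limits.

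Let us comment on related work. Moduli of wild covers of curves go back to Harbater \cite{Har80}, see also \cite{TY20}, and for covers of curves of degree $p$ compactifications were constructed in \cite{Mau05} and \cite{AR12}. The closest analogue of our main result that we know is the properness of the stack of branchvarieties of Alexeev and Knutson \cite{AK10}, where reducedness plays the role of $F$-purity. Our use of invariant theory is modeled on King's moduli of quiver representations \cite{Kin94} and their application to sheaves in \cite{ACK07}. That Cartier operators contract degrees is an observation of Anderson \cite{And00}, and the global generation of $F$-pure modules is well known (cf.\ \cite{Sch14}). The surjectivity of the trace on pluricanonical forms was used by Patakfalvi \cite{Pat14} to prove semipositivity and, by Koll\'ar's method \cite{Kol90}, the projectivity of proper moduli spaces of $F$-pure stable varieties.

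\subsection*{Conventions}
All schemes are over $\Fp$. We fix a power $q$ of $p$ and denote by $F$ the $q$-power Frobenius. In Sections \ref{SecPerverse} and \ref{SecTest} we take $q=p$. A variety is an integral separated scheme of finite type over a field. A \emph{smooth alteration} is a proper, surjective, generically finite morphism of varieties with smooth source. Regularity of sheaves is meant in the sense of Castelnuovo and Mumford. The projection of a family to its base is denoted by $\pi$.

\section{Cartier modules in families}
\label{SecFamilies}

In this section we define families of Cartier modules, following the approach of \cite{PSZ18}, and prove that $F$-pure modules are bounded.

Let $X\to S$ be of finite presentation. We write $X^{(e)}$ for its base change along $F^e\colon S\to S$ and $M^{(e)}$ for the pullback to $X^{(e)}$ of an $\OO_X$-module $M$. The relative Frobenius $\Phi\colon X\to X^{(1)}$ is a finite morphism.

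\begin{Def}
A \emph{Cartier module on $X/S$} is a finitely presented $\OO_X$-module $M$ with a linear map $\varphi\colon\Phi_*M\to M^{(1)}$. It is \emph{$F$-pure} if $\varphi$ is surjective and \emph{flat} if $M$ is flat over $S$. It is \emph{nilpotent} if one of the iterates $\varphi_e\colon\Phi^e_*M\to M^{(e)}$ is zero.
\end{Def}

If $S=\Spec A$ and $X=\Spec R$, then $\varphi$ is an additive map $M\to M\otimes_{A,F}A$ with $\varphi(ar^qm)=(r\otimes a)\varphi(m)$. Since $\Phi$ is affine, Cartier modules can be pulled back along any $T\to S$. By Nakayama's lemma $F$-purity can be tested on geometric fibers.

If $A$ is a perfect field, then $m\otimes a\mapsto a^{1/q}m$ identifies $M^{(1)}$ with $M$, and $\varphi$ becomes a map $\kappa\colon F_*M\to M$ as in the introduction. In this case the images $\kappa^e(M)$ stabilize to an $F$-pure submodule $\underline M$, and the annihilator of an $F$-pure module is a radical ideal \cite[Proposition 2.13, Lemma 2.19]{Bli13}.

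We identify $(\PP^n_S)^{(1)}$ with $\PP^n_S$, so that $\Phi$ raises the coordinates $x_0,\dots,x_n$ to the $q$th power. Then $\varphi$ induces maps $\Phi_*(M(qj))\to M^{(1)}(j)$ for all $j$. For a closed subscheme $X\subseteq\PP^n_S$, a Cartier module on $X/S$ is the same as a Cartier module on $\PP^n_S/S$ that is annihilated by the ideal of $X$.

\begin{Le}
\label{Bounded}
Given $n$ and $P$ there is an $m_0$ such that for every algebraically closed field $k$, every $F$-pure Cartier module $M$ on $\PP^n_k$ with Hilbert polynomial $P$ and every $m\geq m_0$ the following hold.
\begin{enumerate}[(a)]
\item $M$ is $m$-regular.
\item $\kappa\colon H^0(M(qm))\to H^0(M(m))$ is surjective, and $(F_*M)(m)$ is globally generated.
\item With $W=H^0(\OO(1))$ the Koszul complex
\[
\Lambda^2W\otimes H^0(M(m-1))\to W\otimes H^0(M(m))\to H^0(M(m+1))
\]
is exact in the middle.
\end{enumerate}
\end{Le}
\begin{proof}
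For $e\gg0$ and $1\leq i\leq n$ we have $H^i(M(q^e(n+1-i)))=0$. Hence $(F^e_*M)(n+1)$ is $0$-regular, and so its quotient $M(n+1)$ is globally generated.

Globally generated sheaves with a fixed Hilbert polynomial have bounded regularity \cite{Del16}. We recall an argument. Adding one section at a time gives a finite filtration of $M(n+1)$ whose quotients are structure sheaves of non-empty subschemes $Z_\nu$. By Gotzmann's theorem \cite{Got78} the Hilbert polynomial of a subscheme $Z$ has a unique expression
\[
\sum_{i=1}^s\binom{l+a_i-i+1}{a_i},\qquad n\geq a_1\geq\dots\geq a_s\geq0,
\]
and $\OO_Z$ is $s$-regular. Comparing such polynomials for $l\gg0$ amounts to comparing the sequences $(a_i)$ lexicographically, which is a well-ordering. By Neumann's lemma \cite{Neu49}, an element of an ordered abelian group can be written in only finitely many ways as a sum of elements of a well-ordered set of positive elements. So there are finitely many possibilities for the Hilbert polynomials of the $Z_\nu$, and $M$ is $m_1$-regular for some $m_1$ depending only on $n$ and $P$.

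Thus $M$ is a quotient of $\OO(-m_1)^{P(m_1)}$. For the universal quotient $\mathcal U$ over the Quot scheme, the maps $\Phi_*\mathcal U\to\mathcal U^{(1)}$ are represented by a relatively affine scheme of finite type, since $\mathcal U^{(1)}$ is flat \cite[III, 7.7.8]{EGA}. Surjectivity is an open condition. Hence all $M$ under consideration are geometric fibers of one flat $F$-pure Cartier module $(\mathcal U,\varphi)$ over a scheme of finite type over $\Fp$. The kernel of $\varphi$ is flat and commutes with base change. Now (b) follows from Serre's theorems applied to $\ker\varphi$ and $\Phi_*\mathcal U$. Likewise (c) follows from the vanishing of $H^1(M\otimes\Omega^2_{\PP^n}(m+1))$ for large $m$.
\end{proof}

\section{A projective quotient}
\label{SecGIT}

In this section we prove the statement from invariant theory on which everything rests. For Cartier modules one vector space suffices, but in Section \ref{SecVarieties} we will need several.

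Fix ranks $r_1,\dots,r_c$. For each $j$ fix a functor $T_j$ of $c$ vector bundles $E=(E_1,\dots,E_c)$ which is a finite direct sum of terms
\begin{equation}
\label{Contracting}
\Sym^bE_1\otimes E_i\qquad\text{with}\quad b\geq0,\quad b+i<qj.
\end{equation}

\begin{Def}
A \emph{Frobenius presentation} over a scheme $S$ consists of vector bundles $E_j$ of rank $r_j$ on $S$ and surjections $\psi_j\colon T_j(E)\to F^*E_j$ for $j=1,\dots,c$. We denote the stack of Frobenius presentations by $\mathcal A$.
\end{Def}

For $E_j=\Fp^{r_j}$ let $R$ be the affine space $\prod_j\Hom(T_j(E),F^*E_j)$ and $R^\circ\subseteq R$ the open subset where all $\psi_j$ are surjective. The group $G=\prod_j\GL(E_j)$ acts linearly on $R$, and $\mathcal A=[R^\circ/G]$.

\begin{Le}
\label{UniqueLattice}
Let $V$ be a valuation ring with fraction field $K$, and let $(E,\psi)$ be a Frobenius presentation over $K$. There is at most one tuple of $V$-lattices $\Lambda_j\subseteq E_j$ with $\psi_j(T_j(\Lambda))=F^*\Lambda_j$ for all $j$.
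\end{Le}
\begin{proof}
After a faithfully flat extension of $V$ we may assume that $K$ is algebraically closed. Let $\Lambda$ and $\Lambda'$ be two such tuples, and choose $z\in K^\times$ of smallest valuation with $z^j\Lambda_j\subseteq\Lambda'_j$ for all $j$. Suppose that this valuation is positive. Then $z^{qj-1}T_j(\Lambda)\subseteq T_j(\Lambda')$ by (\ref{Contracting}). Applying $\psi_j$ gives $z^{qj-1}F^*\Lambda_j\subseteq F^*\Lambda'_j$, that is, $z^{j-1/q}\Lambda_j\subseteq\Lambda'_j$. So $z^{1-1/(qc)}$ has the same property as $z$, a contradiction. Hence $\Lambda\subseteq\Lambda'$, and equality follows by symmetry.
\end{proof}

\begin{Theo}
\label{GIT}
The stack $\mathcal A$ is proper over $\Fp$ and has finite diagonal. There is a morphism from $\mathcal A$ to a projective scheme $Q$ which is bijective on isomorphism classes of geometric points, and under which an ample line bundle on $Q$ pulls back to a positive power of $\bigotimes_j\det E_j$.
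\end{Theo}
\begin{proof}
The diagonal of $[R^\circ/G]$ is affine. By Lemma \ref{UniqueLattice} it satisfies the valuative criterion of properness, so it is finite.

Let $\chi\colon G\to\mathbb G_m$ be the product of the determinants and put
\[
Q=\Proj\bigoplus_{l\geq0}\{f\in\OO(R)\mid f(g\psi)=\chi(g)^lf(\psi)\}.
\]
By (\ref{Contracting}) the one-parameter subgroup which acts on $E_j$ with weight $j$ acts on $R$ with positive weights. So the only invariant functions are the constants, and $Q$ is projective.

We determine the semistable points over an algebraically closed field. Call a one-parameter subgroup $\lambda$ \emph{admissible} for $\psi$ if $\lim_{t\to0}\lambda(t)\psi$ exists. This means that the component of $\psi_j$ from weight $u$ to weight $v$ vanishes whenever $v<u$. By the Hilbert--Mumford criterion in the form of \cite[Section 2]{Kin94}, the point $\psi$ is semistable if and only if $\langle\chi,\lambda\rangle\geq0$ for all admissible $\lambda$. It is stable if the inequality is strict for all non-trivial admissible $\lambda$.

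Let $\psi\in R^\circ$ and let $\lambda$ be admissible. Let $y$ be the minimum of $w/j$, where $w$ runs through the weights of $\lambda$ on $E_j$ and $j=1,\dots,c$, and let $j$ attain it. Then $qjy$ is a weight of $F^*E_j$. As $\psi_j$ is surjective, some summand $\Sym^bE_1\otimes E_i$ of $T_j(E)$ has a weight $u\leq qjy$. Hence
\[
(b+i)y\leq u\leq qjy,
\]
and (\ref{Contracting}) forces $y\geq0$. So all weights are non-negative, and their sum $\langle\chi,\lambda\rangle$ is positive unless $\lambda$ is trivial. Thus $\psi$ is stable.

If $\psi_j$ is not surjective, then its image lies in $F^*E'$ for a hyperplane $E'\subseteq E_j$. Let $\lambda$ act with weight $-1$ on a complement of $E'$ and trivially on $E'$ and on all other $E_i$. Every $T_i(E)$ has weights $\leq0$ and every $\psi_i$ lands in weight $0$. So $\lambda$ is admissible with $\langle\chi,\lambda\rangle=-1$, and $\psi$ is unstable.

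Therefore $R^\circ$ is both the stable and the semistable locus, and $R^\circ\to Q$ is a geometric quotient \cite[Theorem 1.10 and Appendix 1]{MFK94}. Locally on $Q$ the morphism $\mathcal A\to Q$ has the form $[\Spec A/G]\to\Spec A^G$. It is thus universally closed \cite[Theorems 5.3.1, 9.1.4]{Alp14}, and $\mathcal A$ is proper. Finally, the line bundle on $\mathcal A$ defined by $\chi$ is $\bigotimes_j\det E_j$.
\end{proof}

\begin{Ko}
\label{Criterion}
Let $B$ be a noetherian scheme and $H$ a $B$-scheme with an action of $G$. Assume that there is an equivariant morphism $\iota\colon H\to R^\circ_B$ which is proper and injective on geometric points. Then $[H/G]$ is proper over $B$ with finite diagonal. Its coarse moduli space is projective over $B$, and a power of $\bigotimes_j\det E_j$ descends to a relatively ample line bundle on it.
\end{Ko}
\begin{proof}
The morphism $\iota$ is finite, hence so is $[H/G]\to\mathcal A_B$. This gives the first claim. By \cite{KM97} there is a coarse moduli space, which is proper over $B$. Its induced map to $Q_B$ is proper and quasi-finite, hence finite.
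\end{proof}

\section{The moduli stack of $F$-pure Cartier modules}
\label{SecModuli}

In this section $B$ is a noetherian scheme and $X\subseteq\PP^n_B$ a closed subscheme. For a $B$-scheme $T$ let $\Cart_{X,P}(T)$ be the groupoid of flat $F$-pure Cartier modules on $X_T/T$ whose fibers have Hilbert polynomial $P$.

Fix $m\geq\max\{m_0+1,n+1,2\}$ with $m_0$ as in Lemma \ref{Bounded}. For $M\in\Cart_{X,P}(T)$ and $j\geq m-1$ the sheaf $\pi_*M(j)$ is a vector bundle whose formation commutes with base change. In particular $\pi_*M^{(1)}(j)=F^*\pi_*M(j)$. We put $E=\pi_*M(m)$ and $r=P(m)$.

\begin{Theo}
\label{MainModuli}
$\Cart_{X,P}$ is a proper algebraic stack over $B$ with finite diagonal. Its coarse moduli space is projective over $B$, and a power of $\det E$ descends to a relatively ample line bundle on it. The pullback of $E$ to any proper curve is nef.
\end{Theo}
\begin{proof}
Let $H$ be the functor of objects $(M,\varphi)$ together with a basis of $E$. The pairs consisting of $M$ and the basis lie in the open subscheme of the Quot scheme of $\OO_X(-m)^r$ where the quotient is fiberwise $m$-regular and $\OO^r\to E$ is an isomorphism. As in the proof of Lemma \ref{Bounded}, $H$ is represented by an open subscheme of a relatively affine scheme of finite type over it. So $H$ is separated and of finite type over $B$, and $\Cart_{X,P}=[H/\GL_r]$.

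Let $s$ be the number of monomials of degree $(q-1)m$ in $x_0,\dots,x_n$. Multiplication with these monomials followed by $\varphi$ gives
\[
\psi\colon E^{\oplus s}\longrightarrow\pi_*M(qm)\longrightarrow F^*E.
\]
Both maps are surjective by Lemma \ref{Bounded} (a) and (b). This is a Frobenius presentation with $c=1$ and $T_1(E)=E^{\oplus s}$. We obtain an equivariant morphism $\iota\colon H\to R^\circ_B$ and verify the hypotheses of Corollary \ref{Criterion}.

\emph{$\iota$ is injective on geometric points.} We work over an algebraically closed field and have to recover $(M,\kappa)$ from $\psi$. By Lemma \ref{Bounded} every $v\in H^0(M(m-1))$ has the form $\kappa(w)$, where $w$ is a sum of products of elements of $E$ with monomials of degree $(q-1)m-q$. Since $x_iv=\kappa(x_i^qw)$, the map $\psi$ determines the subspace
\[
\{(x_0v,\dots,x_nv)\mid v\in H^0(M(m-1))\}\subseteq E^{\oplus(n+1)}.
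\]
By Lemma \ref{Bounded} (c) it therefore determines the kernel of $W\otimes E\to H^0(M(m+1))$. This kernel is $H^0(\mathcal K(1))$, where $\mathcal K$ is the kernel of $E\otimes\OO\to M(m)$. As $M$ is $m$-regular, $\mathcal K$ is $1$-regular, so that $\mathcal K(1)$ is globally generated. Hence $\psi$ determines $M$ as a quotient of $E\otimes\OO(-m)$. It also determines $\kappa$ on $H^0(M(qm))$, and these sections generate $(F_*M)(m)$.

\emph{$\iota$ is proper.} Let $V$ be a discrete valuation ring over $B$ with fraction field $K$. Suppose we are given a $K$-point of $H$ whose image extends to a $V$-point of $R^\circ_B$. This means that we have an $F$-pure module $M$ on $X_K/K$ and a lattice $\Lambda\subseteq E$, spanned by the given basis, with $\psi(\Lambda^{\oplus s})=F^*\Lambda$. Consider the graded modules
\[
\Gamma=\bigoplus_{j\geq0}H^0(M(j))\qquad\text{and}\qquad N=V[x_0,\dots,x_n]\cdot\Lambda\subseteq\Gamma.
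\]
The maps $\varphi\colon\Gamma_{qj}\to F^*\Gamma_j$ are $K$-linear and satisfy $\varphi(x_i^q\gamma)=x_i\varphi(\gamma)$. Hence $N'=\bigoplus_j\varphi(N_{qj})$ is a graded $V[x_0,\dots,x_n]$-submodule of $F^*\Gamma$. It is generated by elements $\varphi(x^a\gamma)$ with $\gamma\in\Lambda$ and $0\leq a_i<q$. These have degree at most
\[
\frac{(n+1)(q-1)+m}{q}\leq m.
\]
Moreover $N'_m=F^*\Lambda$ by assumption. It follows that $N'_j=F^*N_j$ for all $j\geq m$.

So $\varphi$ extends to a surjective Cartier structure on the sheaf $\widetilde N$. This sheaf is flat over $V$, has generic fiber $M$ and is annihilated by the ideal of $X_V$. It is thus an object of $\Cart_{X,P}(V)$. The lattice $H^0(\widetilde N(m))$ carries the associated Frobenius presentation over $V$, so it equals $\Lambda$ by Lemma \ref{UniqueLattice}. Hence the $K$-point extends to a $V$-point of $H$.

It remains to prove that $E$ is nef on a smooth proper curve $C$ over a field. Iterating $\psi$ shows that $F^{e*}E$ is a quotient of a direct sum of copies of $E$. If $L$ is a line bundle such that $E\otimes L$ is globally generated, then so is $F^{e*}E\otimes L$. An invertible quotient $L'$ of $E$ therefore satisfies $q^e\deg L'+\deg L\geq0$ for all $e$, whence $\deg L'\geq0$.
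\end{proof}

\begin{Bsp}
Let $B=\Spec k$ with $k$ algebraically closed and let $P=d$ be constant. An $F$-pure module of finite length has radical annihilator. So it is a sum of vector spaces placed at distinct points, each with a bijective $q^{-1}$-linear map. Such a map has a basis of fixed vectors. Hence the points of the moduli space are the effective zero-cycles of degree $d$ on $X$.
\end{Bsp}

\section{Moduli of perverse sheaves}
\label{SecPerverse}

In this section $q=p$ and $X\subseteq\PP^n_k$ is a closed subscheme over an algebraically closed field $k$. We use two known results. First, the category of Cartier crystals on $X$, that is, of Cartier modules up to nilpotence, is equivalent to the category of minimal Cartier modules. The minimal module attached to $M$ is the quotient of $\underline M$ by its largest nilpotent submodule \cite[Section 3]{BB11}. Second, the category of Cartier crystals is anti-equivalent to that of perverse constructible $\Fp$-sheaves on $X$ (the main theorem of \cite{Bau23}, cf.\ \cite{EK04} for smooth $X$). We define the \emph{Hilbert polynomial} of a perverse sheaf to be that of the corresponding minimal module.

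\begin{Theo}
\label{PerverseModuli}
The minimal modules form an open substack of $\Cart_{X,P}$. Its coarse moduli space is a quasi-projective scheme whose $k$-points are the isomorphism classes of perverse $\Fp$-sheaves on $X$ with Hilbert polynomial $P$. The perverse sheaf attached to any other $k$-point of $\Cart_{X,P}$ has a Hilbert polynomial $P'$ with $P'(l)<P(l)$ for $l\gg0$.
\end{Theo}
\begin{proof}
Let $M\in\Cart_{X,P}(T)$ and consider on $\PP^n_T$ the adjoint of $\varphi$,
\[
\varphi^\flat\colon M\longrightarrow\Phi^!M^{(1)}=\mathcal Hom(\Phi_*\OO,M^{(1)}).
\]
As $\Phi$ is finite locally free, the target is flat over $T$ and commutes with base change. On a geometric fiber the kernel of $\varphi^\flat$ is the largest submodule killed by $\kappa$. It vanishes if and only if the fiber is minimal. The set of points of $\PP^n_T$ at which $\varphi^\flat$ is injective on the fiber is open \cite[IV, 11.3.7]{EGA}, and its complement has closed image in $T$. This proves openness.

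The coarse moduli space of an open substack is open in the projective scheme of Theorem \ref{MainModuli}, and its points are as stated by the two equivalences above. If $M$ is $F$-pure and not minimal, then its minimal module is a quotient of $M$ by a non-zero subsheaf. This gives the last claim.
\end{proof}

\begin{Bem}
We do not claim that the minimal modules are dense in $\Cart_{X,P}$. Their closure is the canonical compactification of the moduli of perverse sheaves.
\end{Bem}

\section{Test modules over a general base}
\label{SecTest}

In this section $q=p$ and all varieties are over a perfect field $k$. We first compare Cartier modules on $X/S$ with Cartier modules on the total space $X$. Then we show that a flat $F$-pure family computes the test module. Finally we use Theorem \ref{MainModuli} to produce such a family.

Let $S=\Spec A$, where $A$ is a localization of a smooth $k$-domain, and let $C\colon F_*\omega\to\omega$ be the Cartier operator on $\omega=\omega_S$. For a Cartier module $M$ on $X/S$ we define a $p^{-1}$-linear operator on $M\otimes_A\omega$ by
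\[
\kappa(m\otimes w)=\sum_im_i\otimes C(a_iw),\qquad\text{where }\varphi(m)=\sum_im_i\otimes a_i.
\]
By induction $\kappa^e$ is given by the same formula with $\varphi_e$ and $C^e$ in place of $\varphi$ and $C$.

\begin{Le}
\label{Dictionary}
\begin{enumerate}[(a)]
\item The assignment $\varphi\mapsto\kappa$ is a bijection onto the set of $\OO_X$-linear maps $F_*(M\otimes\omega)\to M\otimes\omega$. A submodule $U\subseteq M$ satisfies $\varphi(U)\subseteq U^{(1)}$ if and only if $U\otimes\omega$ is stable under $\kappa$. Moreover, $\varphi_e=0$ if and only if $\kappa^e=0$.
\item If $N$ is flat and $F$-pure, then $\kappa^e(N\otimes J)=N\otimes C^e(J)$ for every submodule $J\subseteq\omega$.
\end{enumerate}
\end{Le}
\begin{proof}
The $A$-module $F^e_*\omega$ is finite projective, and $\Hom_A(F^e_*\omega,\omega)$ is freely generated by $C^e$ over $F^e_*A$. Hence
\[
M\otimes_AF^e_*A\longrightarrow\Hom_A(F^e_*\omega,M\otimes\omega),\qquad m\otimes a\longmapsto[w\mapsto m\otimes C^e(aw)],
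\]
is an isomorphism which is natural in $M$. It sends $\varphi_e(m)$ to $[w\mapsto\kappa^e(m\otimes w)]$, and (a) follows. In (b) the inclusion from left to right is clear from the formula for $\kappa^e$. Conversely, given $v\in N$ choose $v'$ with $\varphi_e(v')=v\otimes1$. Then $\kappa^e(v'\otimes w)=v\otimes C^e(w)$.
\end{proof}

We recall the definition of the test module from \cite[Section 1]{BS16}. Let $M$ be a coherent module over a Cartier algebra. Call a submodule $U$ \emph{large} if $H^0_\eta(M_\eta)/H^0_\eta(U_\eta)$ is nilpotent for every point $\eta$, where $H^0_\eta$ denotes $\eta$-power torsion. Then $\tau(M)$ is the smallest large submodule. It is $F$-pure, and it exists on schemes essentially of finite type over an $F$-finite field \cite[Section 3]{BS16}. We write $\tau(M,\mathfrak a^t)$ for the test module with respect to the algebra generated by the $\kappa^e\mathfrak a^{\lceil tp^e\rceil}$, $e\geq1$.

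\begin{Le}
\label{LargeGeometric}
Let $L$ be the function field of a variety, $M$ a Cartier module on $X/L$ and $U\subseteq M$ a Cartier submodule. Then $U\otimes\omega_L$ is large if and only if $U_{\bar L}\subseteq M_{\bar L}$ is large.
\end{Le}
\begin{proof}
Put $D_\eta=H^0_\eta(M_\eta)/H^0_\eta(U_\eta)$. By Lemma \ref{Dictionary} (a) the submodule $U\otimes\omega_L$ is large if and only if on each $D_\eta$ some $\varphi_e$ vanishes. This can be tested after the faithfully flat extension $L\to\bar L$. By flat base change $D_\eta\otimes_L\bar L$ is the direct sum of the corresponding modules at the finitely many points of $X_{\bar L}$ above $\eta$.
\end{proof}

\begin{Prop}
\label{FlatComputesTau}
Let $S$ be a smooth variety with function field $L$. Let $M$ and $N$ be Cartier modules on $X/S$, where $M$ has no $\OO_S$-torsion and $N$ is flat and $F$-pure. Assume that $N_L$ is a Cartier submodule of $M_L$.
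\begin{enumerate}[(a)]
\item We have $N\subseteq M$ inside $M_L$.
\item If $N_{\bar L}=\tau(M_{\bar L})$, then $\tau(M\otimes\omega_S,\mathfrak a^t)=N\otimes\tau(\omega_S,\mathfrak a^t)$ for every non-zero ideal $\mathfrak a\subseteq\OO_S$ and every $t\geq0$.
\end{enumerate}
\end{Prop}
\begin{proof}
Both claims are local, so we may assume that $S=\Spec A$ and $X$ are affine. Choose $0\neq d\in A$ with $dN\subseteq M$. Since $A$ is regular we have $C^e(d\omega)=\omega$ for $e\gg0$. By Lemma \ref{Dictionary} (b),
\[
N\otimes\omega=\kappa^e(N\otimes d\omega)\subseteq\kappa^e(M\otimes\omega)\subseteq M\otimes\omega.
\]
This proves (a).

By the same lemma $N\otimes\tau(\omega,\mathfrak a^t)$ is stable under all $\kappa^e\mathfrak a^{\lceil tp^e\rceil}$. As $M$ has no $A$-torsion, $H^0_\eta(M_\eta)=0$ unless $\eta$ lies in the generic fiber, where $\mathfrak a$ is the unit ideal. So $N\otimes\tau(\omega,\mathfrak a^t)$ is large by Lemma \ref{LargeGeometric}.

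Let $U\otimes\omega$ be any large submodule for this Cartier algebra. Lemma \ref{LargeGeometric} gives $U_{\bar L}\supseteq N_{\bar L}$. Hence $U\supseteq dN$ for some $0\neq d\in A$. It follows that $U\otimes\omega$ contains $N\otimes J$, where
\[
J=\sum_{e\geq1}C^e(\mathfrak a^{\lceil tp^e\rceil}d\,\omega).
\]
The module $J$ is non-zero and stable under all $C^e\mathfrak a^{\lceil tp^e\rceil}$, so it contains $\tau(\omega,\mathfrak a^t)$. This proves (b).
\end{proof}

\begin{Le}
\label{Extension}
Over a perfect field, every $F$-pure Cartier module $M$ on $\mathbb A^n$ extends to an $F$-pure Cartier module on $\PP^n$.
\end{Le}
\begin{proof}
Let $j\colon\mathbb A^n\to\PP^n$ be the inclusion, $D$ the hyperplane at infinity and $M'\subseteq j_*M$ a coherent extension. Choose $a\geq0$ with $\kappa(M')\subseteq M'(aD)$. Then
\[
\kappa(M'(paD))\subseteq M'(2aD)\subseteq M'(paD).
\]
So $M'(paD)$ is a Cartier module, and $\underline{M'(paD)}$ is the required extension.
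\end{proof}

Let $M$ be a Cartier module on $X/S$ and $S'\to S$ a smooth alteration. The \emph{strict transform} of $M$ is the quotient of $M_{S'}$ by its $\OO_{S'}$-torsion. It is again a Cartier module, because $\varphi$ is $\OO_{S'}$-linear and the Frobenius of $S'$ is flat.

\begin{Theo}
\label{TestFlattening}
Let $S$ be a variety, $X\to S$ separated and of finite type and $M$ a Cartier module on $X/S$. There is a smooth alteration $S'\to S$ and a flat $F$-pure Cartier module $N$ on $X_{S'}/S'$ such that the following hold.
\begin{enumerate}[(a)]
\item For every smooth alteration $S''\to S'$ the module $N_{S''}$ is a submodule of the strict transform $M''$ of $M$, and
\[
\tau(M''\otimes\omega_{S''},\mathfrak a^t)=N_{S''}\otimes\tau(\omega_{S''},\mathfrak a^t)
\]
for every non-zero ideal $\mathfrak a\subseteq\OO_{S''}$ and every $t\geq0$.
\item If $S$ is proper and $X$ is closed in $\PP^n_S$, then $\pi_*N(m)$ is a nef vector bundle for $m\gg0$. Its determinant is semiample, with Iitaka dimension equal to the dimension of the image of $S'$ in the coarse moduli space of $F$-pure Cartier modules on $\PP^n_k$.
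\end{enumerate}
\end{Theo}
\begin{proof}
Let $K$ be the function field of $S$ and $T=\tau(M_{\bar K})$. Cover $X$ by finitely many affine open sets $U_i$, each closed in $\mathbb A^n_{S_i}$ for some affine open $S_i\subseteq S$. By Lemma \ref{Extension} the restriction of $T$ to $U_{i,\bar K}$ extends to an $F$-pure module on $\PP^n_{\bar K}$. This is a $\bar K$-point of one of the stacks $\mathcal C_i=\Cart_{\PP^n_k,P_i}$.

An algebraic stack of finite type with finite diagonal admits a finite surjection from a scheme \cite[Theorem 2.7]{EHKV01}. Let $Z_i\to\mathcal C_i$ be such a surjection. By Theorem \ref{MainModuli} the scheme $Z_i$ is proper over $k$. Lift our points to the $Z_i$. There is a finite extension $K'$ of $K$ over which the submodule $T$, the lifts and the isomorphisms identifying the associated modules with $T$ on the $U_i$ are all defined. Normalize in $K'$ the closure of the image of $\Spec K'\to S\times\prod_iZ_i$, and let $S'$ be a smooth alteration of the result \cite{dJ96}. Let $L\subseteq\bar K$ be its function field.

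The morphism $S'\to\mathcal C_i$ gives a flat $F$-pure module on $\PP^n_{S'}$. Let $N_i$ be its restriction to affine space over the preimage of $S_i$. Being flat, $N_i$ embeds in its generic fiber, which is the restriction of $T_L$. In particular it is annihilated by the ideal of $U_i$. On the overlaps Proposition \ref{FlatComputesTau} (a) gives $N_i\subseteq N_j$ and $N_j\subseteq N_i$. So the $N_i$ glue to a flat $F$-pure module $N$ with $N_L=T_L$.

Flatness and $F$-purity are preserved by base change, so (a) follows from Proposition \ref{FlatComputesTau} applied over $S''$. In the situation of (b) the module $N$ itself defines a morphism $S'\to\Cart_{\PP^n_k,P}$, and the claim follows from Theorem \ref{MainModuli}.
\end{proof}

\begin{Bem}
Suppose that $S'$ is a curve and $u$ is a local parameter at $s\in S'$. Then Theorem \ref{TestFlattening} says that near $s$ the test module filtration along $u$ is $u^{\lfloor t\rfloor}N\otimes\omega_{S'}$. It jumps only at integers, and its graded pieces are copies of the fiber $N_s$. So after a finite base change the associated graded, which is the candidate for nearby cycles in \cite{BS16}, is the limit of the test module in the moduli space whenever $X$ is projective over $S$.
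\end{Bem}

\section{Canonically polarized varieties}
\label{SecVarieties}

So far the ambient projective space was fixed. In this section we let it be the projective space on the sections of the module itself. Here $q$ is again an arbitrary power of $p$.

If $X$ is Gorenstein and $L=\omega_X^{q-1}$, then the Frobenius trace is a map $F_*L^{-1}\to\OO_X$. It induces maps $H^0(L^{qj-1})\to H^0(L^j)$. This suggests the following definition, in which $h\colon\mathbb Z_{\geq1}\to\mathbb N$ is a function and $r=h(1)$.

\begin{Def}
A \emph{Cartier cone} over $S$ with Hilbert function $h$ consists of
\begin{enumerate}[(a)]
\item vector bundles $\Gamma_j$ of rank $h(j)$ on $S$ for $j\geq1$,
\item the structure of a graded $\Sym\Gamma_1$-module of finite type on $\Gamma=\bigoplus_j\Gamma_j$ such that $x\cdot y=y\cdot x$ for $x,y\in\Gamma_1$,
\item surjective $\OO_S$-linear maps $\varphi\colon\Gamma_{qj-1}\to F^*\Gamma_j$ for $j\geq1$ with $\varphi(x^q\gamma)=(x\otimes1)\varphi(\gamma)$ for $x\in\Gamma_1$.
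\end{enumerate}
We denote the stack of Cartier cones by $\Cone_{q,h}$.
\end{Def}

\begin{Theo}
\label{ConeModuli}
$\Cone_{q,h}$ is a proper algebraic stack over $\Fp$ with finite diagonal and projective coarse moduli space.
\end{Theo}
\begin{proof}
We first show that $\Gamma$ is generated in degrees $\leq r+1$. By Nakayama's lemma we may work over an algebraically closed field, where we write $\kappa$ for $\varphi$. Let $x_1,\dots,x_r$ be a basis of $\Gamma_1$ and let $\Gamma$ be generated in degrees $\leq c_0$. As $\kappa^e$ is surjective, $\Gamma$ is also generated by elements $\kappa^e(x^a\gamma)$ with $0\leq a_i<q^e$ and $\deg\gamma\leq c_0$. Since $\kappa^e$ maps degree $q^ej-\frac{q^e-1}{q-1}$ to degree $j$, these have degree at most $r+\frac1{q-1}+c_0q^{-e}$. The claim follows for $e\gg0$.

For $c\geq r+1$ let $H_c$ be the functor of Cartier cones with bases of $\Gamma_1,\dots,\Gamma_c$. Put $A=\Fp[x_1,\dots,x_r]$. The graded quotients of $\bigoplus_{j\leq c}A(-j)^{h(j)}$ whose pieces are locally free of ranks $h(j)$ are represented by a quasi-projective scheme. Indeed, this is a multigraded Hilbert scheme \cite[Theorem 1.1]{HS04} for the bigraded symmetric algebra of this free module. That the generators of degree $j$ map to a basis of $\Gamma_j$ is an open condition, and the symmetry in (b) is a closed one.

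A map $\varphi$ as in (c) is a homomorphism from the finitely generated graded module $\bigoplus_j\Gamma_{qj-1}$, on which $x_i$ acts through $x_i^q$, to $F^*\Gamma$. Such homomorphisms form a closed subscheme of a vector bundle. Surjectivity has to be checked only in degrees $\leq c$, so it is open. Hence $H_c$ is a separated scheme of finite type and $\Cone_{q,h}=[H_c/G]$ with $G=\prod_{j\leq c}\GL_{h(j)}$.

In particular the stack is of finite type. So we can fix $c\geq r+1$ such that every $\Gamma$ over a field has a presentation with generators and relations in degrees $\leq c$. The module $\bigoplus_j\Gamma_{qj-1}$ is generated by elements $x^a\gamma$ with $0\leq a_i<q$ and $\deg\gamma\leq c$. These lie in the pieces with $j\leq c$, because
\begin{equation}
\label{ConeDegree}
r(q-1)+c\leq qc-1.
\end{equation}
For $j\leq c$, multiplication followed by $\varphi$ gives a surjection
\[
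\psi_j\colon T_j=\bigoplus_{i\leq\min\{c,\,qj-1\}}\Sym^{qj-1-i}\Gamma_1\otimes\Gamma_i\longrightarrow\Gamma_{qj-1}\longrightarrow F^*\Gamma_j.
\]
The $T_j$ satisfy (\ref{Contracting}), so we obtain an equivariant morphism $\iota\colon H_c\to R^\circ$. We again verify the hypotheses of Corollary \ref{Criterion}.

Over an algebraically closed field the identity $\psi_{j+1}(x^qw)=(x\otimes1)\psi_j(w)$ and the surjectivity of $\psi_j$ show that $\psi$ determines the multiplication $\Gamma_1\otimes\Gamma_j\to\Gamma_{j+1}$ for $j<c$. By the choice of $c$ it determines the module $\Gamma$, and by (\ref{ConeDegree}) it determines $\varphi$. So $\iota$ is injective on geometric points.

Let $V$ be a discrete valuation ring with fraction field $K$, let $\Gamma$ be a Cartier cone over $K$, and let $\Lambda_j\subseteq\Gamma_j$ for $j\leq c$ be lattices with $\psi_j(T_j(\Lambda))=F^*\Lambda_j$. Let $N\subseteq\Gamma$ be the $\Sym\Lambda_1$-submodule generated by the $\Lambda_j$. Each $N_j$ is a lattice in $\Gamma_j$. The submodule $N'=\bigoplus_j\varphi(N_{qj-1})$ of $F^*\Gamma$ is generated in degrees $\leq c$ by (\ref{ConeDegree}), and $N'_j=F^*\Lambda_j$ for $j\leq c$. Hence $N'=F^*N$, and in particular $N_j=\Lambda_j$ for $j\leq c$. Thus $N$ is a Cartier cone over $V$ with the given lattices. This is the valuative criterion of properness for $\iota$.
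\end{proof}

Consider the stack of flat proper families $X\to T$ of finite presentation whose geometric fibers are connected, Gorenstein and $F$-pure, with $\omega_{X/T}$ relatively ample and with $\chi(X_t,\omega^l)=P(l)$ for a fixed polynomial $P$. The smooth families form an open substack. Let $\mathcal M$ be any open substack of finite type over $\Fp$.

We will use duality for the relative Frobenius of a flat Gorenstein family (cf.\ \cite{Con00}, \cite[Section 2]{PSZ18}). There is a trace $\operatorname{Tr}\colon\Phi_*\omega_{X/T}^{1-q}\to\OO_{X^{(1)}}$, compatible with base change, such that every map $\Phi_*L^{-1}\to\OO_{X^{(1)}}$ with $L$ invertible is $\operatorname{Tr}\circ\,\Phi_*\theta$ for a unique $\theta\colon L^{-1}\to\omega_{X/T}^{1-q}$. The trace is surjective if and only if the geometric fibers are $F$-pure.

\begin{Theo}
\label{VarietiesOpen}
For $q\gg0$ and $h(j)=P((q-1)j)$ the assignment
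\[
X/T\longmapsto\Big(\bigoplus_{j\geq1}\pi_*\omega_{X/T}^{(q-1)j},\ \operatorname{Tr}\Big)
\]
defines an open immersion $\mathcal M\to\Cone_{q,h}$.
\end{Theo}
\begin{proof}
Since $\mathcal M$ is of finite type, there is an $l_0\geq1$ such that for all $l\geq l_0$ and all geometric points $X$ of $\mathcal M$ the following hold. The higher cohomology of $\omega_X^l$ vanishes, its section ring is generated in degree one, and the trace of the $p$-power Frobenius
\[
H^0(\omega_X^{p(l-1)+1})\longrightarrow H^0(\omega_X^l)
\]
is surjective. For the last point apply Serre vanishing to the kernel of the trace, which is flat over the base. By iteration $H^0(\omega_X^{q(l-1)+1})\to H^0(\omega_X^l)$ is surjective for every $q$. Let $q>l_0$. For $l=(q-1)j$ we have $q(l-1)+1=(q-1)(qj-1)$. So the assignment does define a morphism $\mathcal M\to\Cone_{q,h}$.

We now cut out its image by open conditions. Let $\Gamma$ be a Cartier cone over a noetherian scheme $T$. First we require that $\Gamma$ is generated by $\Gamma_1$. This is open, since it concerns only degrees $\leq r+1$. By the symmetry in (b) the rule $x_1\cdots x_j\mapsto(x_1\cdots x_{j-1})\cdot x_j$ is well defined. It identifies $\OO_T\oplus\Gamma$ with a quotient algebra of $\Sym\Gamma_1$. So $X=\Proj(\OO_T\oplus\Gamma)$ is flat and projective over $T$. With $L=\OO_X(1)$ the map $\varphi$ sheafifies to a surjection $\Phi_*L^{-1}\to\OO_{X^{(1)}}$.

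Second we require that $H^i(X_t,L^j)=0$ and that $\Gamma_j\otimes k(t)\to H^0(X_t,L^j)$ is bijective for all $i,j\geq1$. For $j\gg0$ this holds at every $t\in T$. For each of the finitely many remaining $j$ it is an open condition by cohomology and base change.

Third we require that $X_t$ is a point of $\mathcal M$, which is open because the properties defining $\mathcal M$ are open in flat projective families. Then $\varphi=\operatorname{Tr}\circ\,\Phi_*\theta$ for a unique $\theta\colon L^{-1}\to\omega_{X/T}^{1-q}$. Finally we require that $\theta$ is an isomorphism on $X_t$, which is open by properness.

These conditions define an open substack $\mathcal U\subseteq\Cone_{q,h}$ through which our morphism factors. Sending $\Gamma$ to $X$ gives a morphism $\mathcal U\to\mathcal M$. The composite $\mathcal M\to\mathcal U\to\mathcal M$ is isomorphic to the identity, as $\omega_{X/T}$ is relatively ample. For an object of $\mathcal U$ we have $\Gamma_j=\pi_*L^j$, and $\theta$ identifies $(L,\varphi)$ with $(\omega_{X/T}^{q-1},\operatorname{Tr})$. So the other composite is isomorphic to the identity as well.
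\end{proof}

\begin{Bem}
Nodal curves are Gorenstein and $F$-pure. For $g\geq2$ we may therefore take $\mathcal M=\overline{\mathcal M}_g$ over $\Fp$. This stack is proper, so it is open and closed in $\Cone_{q,h}$, and the closure of $\mathcal M_g$ is the Deligne--Mumford compactification. In higher dimension a boundary point is a graded module which need not be generated in degree one. Its annihilator is a radical ideal, so it defines a reduced projective scheme together with a coherent sheaf on it. We do not know whether the closure of $\mathcal M$ becomes independent of $q$ for large $q$.
\end{Bem}

\end{document}
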